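\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{The component structure of supercritical random subgraphs of arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let the edges of a finite graph be present independently, and suppose that each vertex is joined to one of two sets $X,Y$ with probability at least $\theta$. We show that, once the edge intensities are multiplied by $1+\eps$, the probability that $X$ and $Y$ are separated is exponentially small in the minimum cut between them. The rate depends only on $\theta$ and $\eps$: no symmetry, expansion or degree bound is needed.

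It follows that the components outside the giant are controlled by the isoperimetric profile of the host graph. In particular, the second largest component in supercritical percolation on any $n$-vertex transitive graph of bounded degree has size $O(\log^2 n)$. We also show that the emergence of the giant is a local property in every graph with a polylogarithmic isoperimetric inequality. This extends Schramm's locality conjecture, proved by Easo and Hutchcroft, to graphs with no symmetry.
\end{abstract}

\section{Introduction}\label{sec.intro}

A \emph{network} $G=(V,w)$ is a set $V$ of $n$ vertices with a finite weight $w(e)\ge0$ on each pair $e$ of vertices. For $\beta>0$, the random multigraph $G(\beta)$ has a Poisson number of edges with mean $\beta w(e)$ on each pair $e$, independently. We call $\beta$ the \emph{level}, and write $\pr_\beta$ for the law of $G(\beta)$. The usual random subgraph $G_p$ of a graph corresponds to level 1 with weight $\log(1/q)$ on each edge, where $q=1-p$. Let $L_j$ be the size of the $j$-th largest component. The \emph{fragment} $\cZ$ is what remains when a largest component is removed. An event holds \emph{with high probability} (whp) if its probability tends to 1 as $n\to\infty$.

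For the hypercube $Q^d$, Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} showed that there is a giant component when $p=(1+\eps)/d$, and Bollob\'as, Kohayakawa and \L uczak~\cite{BKL} showed that the other components then have size $O(d)$. For fixed $p<1/2$, McDiarmid, Scott and Withers~\cite{MSW}, extending work of Weber, gave a detailed description of the fragment; in particular $L_2=\lfloor1/\log_2(1/q)\rfloor$ whp. Behind these results is a simple principle: the price of separating a set from the giant is proportional to the number of edges that must be cut.

This principle has been hard to establish in other geometries. For $\mathbb Z^d$ it comes from the theorem of Grimmett and Marstrand~\cite{GM}. It was proved for nonamenable transitive graphs by Hermon and Hutchcroft~\cite{HH}, for transitive graphs of polynomial growth by Contreras, Martineau and Tassion~\cite{CMT}, and recently for every infinite transitive graph by Diskin, Easo, Radhakrishnan, Sudakov and Tassion~\cite{DERST}, with constants depending on the graph. Without symmetry there are results deep in the supercritical phase. Easo, Severo and Tassion~\cite{EST} bounded the number of minimal cutsets in uniformly percolating graphs, which handles $p$ near 1. Hartarsky, Severo and Teixeira~\cite{HST} treated networks whose weighted isoperimetric profile is sufficiently large at all scales. For general finite transitive graphs, Easo and Hutchcroft~\cite{EH} determined when the supercritical giant is unique; for bounded degrees their bound on $L_2$ has order $n/\sqrt{\log n}$.

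Here we prove the principle for all networks, arbitrarily close to the point where percolation begins. There are five theorems. The first is the main one, the next two concern the fragment, and the last two concern locality and infinite graphs.

For disjoint sets $X,Y$ of vertices, let $w(X,Y)$ be the total weight of the pairs between them, and let $w(\partial S)=w(S,V\setminus S)$. The \emph{minimum cut} is
\[ \lambda(X,Y)=\min\{w(\partial S): X\subseteq S\subseteq V\setminus Y\}. \]
Write $X\con Y$ if some path in the random graph joins $X$ to $Y$. A pair $(X,Y)$ of disjoint non-empty sets is \emph{$\theta$-covering} if $\pr_1(z\con X\cup Y)\ge\theta$ for each vertex $z\notin X\cup Y$.

\begin{theorem}\label{thm.cut}
For all $\theta,\eps\in(0,1]$ there is $c=c(\theta,\eps)>0$ such that each $\theta$-covering pair $(X,Y)$ in each network satisfies
\[ e^{-(1+\eps)\lambda(X,Y)}\;\le\;\pr_{1+\eps}(X\ncon Y)\;\le\;e^{-c\,\lambda(X,Y)}. \]
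\end{theorem}

The lower bound is just the probability that a given minimum cut contains no edge. For the upper bound, the increase in level cannot be avoided. Consider a path of $\lceil e^\lambda\rceil$ edges, each of large weight $\lambda$. Its ends form a $\frac14$-covering pair with minimum cut $\lambda$, but at level 1 they are separated with probability at least $1-1/e$.

Next we turn to the fragment. Let $C_v$ be the component of $v$, and define the \emph{isoperimetric profile} by
\[ \Phi(k)=\min\{w(\partial S): k\le|S|\le n/2\}. \]

\begin{theorem}\label{thm.frag}
For all $\theta,\eps\in(0,1]$ there are $c,C>0$ such that the following holds. Suppose that $\pr_1(x\con y)\ge\theta$ for all vertices $x,y$ of a network. Then for each vertex $v$ and each $1\le k\le\theta n/8$,
\[ \pr_{1+\eps}(v\in\cZ \mbox{ and } |C_v|\ge k)\le Ce^{-c\,\Phi(k)}. \]
Hence $\pr_{1+\eps}(L_2\ge k)\le C(n/k)e^{-c\,\Phi(k)}$.
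\end{theorem}

Thus whp $L_2<k$ as soon as $\Phi(k)$ is a large multiple of $\log n$. This gives the familiar orders $\log n$ for complete graphs and expanders, $(\log n)^{d/(d-1)}$ for $d$-dimensional tori, and $1/p$ for the hypercube. In a transitive graph, the hypothesis follows from the mere existence of a giant.

\begin{theorem}\label{thm.trans}
Fix $0<\eps<1$. Let $G$ be a connected vertex-transitive simple graph with $n$ vertices and degree $d$, and let $p<1$ be such that $L_1\ge\eps n$ in $G_{(1-\eps)p}$ with probability at least $\eps$. Then $G_p$ satisfies the following.
\begin{enumerate}
\item[(a)] There are $c,C>0$, depending only on $\eps$, such that
\[ \pr(v\in\cZ \mbox{ and } |C_v|\ge k)\le Cq^{c\,\phi(k)} \]
for each $v$ and each $1\le k\le cn$. Here $\phi(k)$ is the least number of edges leaving a set of size between $k$ and $n/2$.
\item[(b)] If $d$ is fixed, then there is $M=M(d,\eps)$ such that $L_2\le M\log^2n$ whp.
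\end{enumerate}
\end{theorem}

The bound in part (b) is attained by the two-dimensional torus. That this should be the worst case was suggested by Easo and Hutchcroft in an arXiv version of~\cite{EH}.

Our fourth theorem says that the hypothesis of Theorem~\ref{thm.frag} can be checked locally. If components of a large constant size are likely, then a giant is about to form.

\begin{theorem}\label{thm.local}
For all $\theta,\eps\in(0,1]$ there is $k_*$ such that the following holds for each $k\ge k_*$ and each network. Suppose that
\begin{enumerate}
\item[(i)] $w(\partial S)\ge(\log_2|S|)^{100}$ whenever $k\le|S|\le n/2$, and
\item[(ii)] $\pr_1(|C_v|\ge k)\ge\theta$ for each vertex $v$.
\end{enumerate}
Then $\pr_{1+\eps}(x\con y)\ge\theta^2/2$ for all vertices $x,y$.
\end{theorem}

We have not tried to optimise the exponent 100. A path with $n$ vertices and weights $\frac12\log n$ shows that it cannot be taken below 1.

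Since no constant depends on the network, the results pass to infinite networks. By this we mean that $V$ is countably infinite and the total weight at each vertex is finite. We now set $\Phi(k)=\inf\{w(\partial S):k\le|S|<\infty\}$.

\begin{theorem}\label{thm.inf}
For all $\theta,\eps\in(0,1]$ there are $c,k_*>0$ such that each infinite network satisfies the following.
\begin{enumerate}
\item[(a)] If $\pr_1(|C_v|=\infty)\ge\theta$ for each $v$, then $\pr_{1+\eps}(k\le|C_v|<\infty)\le e^{-c\,\Phi(k)}$ for all $v$ and $k$.
\item[(b)] Let $k\ge k_*$. If $w(\partial S)\ge(\log_2|S|)^{100}$ whenever $k\le|S|<\infty$, and $\pr_1(|C_v|\ge k)\ge\theta$ for each $v$, then $\pr_{1+\eps}(|C_v|=\infty)\ge\theta^2/8$ for each $v$.
\end{enumerate}
\end{theorem}

For transitive graphs, part (a) is the volume bound of~\cite{DERST}. To interpret part (b), recall that infinite transitive graphs of superlinear growth satisfy $|\partial S|\ge c|S|^{1/3}$ for an absolute constant $c$, by work of Tessera and Tointon~\cite{TT}. So if such graphs $G_i$ converge locally to $G$, then part (b) gives $\limsup p_c(G_i)\le p_c(G)$. This is the hard half of Schramm's locality conjecture (see~\cite{BNP}), which was proved by Easo and Hutchcroft~\cite{EHloc}; Easo~\cite{Easo} treated finite transitive graphs of bounded degree. Our proof is independent of theirs, and shows that transitivity is needed only to supply an isoperimetric inequality.
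\bigskip

\noindent{\bf Notation}
\smallskip

The graphs $G(\beta)$ are coupled so that they increase with $\beta$, with independent increments. We write $C_A$ for the set of vertices joined to $A$, including $A$ itself, and $\Ex[f;E]$ for $\Ex[f\,\ind_E]$. Parallel edges count as different edges. Logarithms are natural unless a base is shown. We use Harris's inequality and the BK inequality (see~\cite{Grimmett}), and the max-flow min-cut theorem, without further reference.
\bigskip

\noindent{\bf Plan of the paper}
\smallskip

Section~\ref{sec.prelim} contains three lemmas comparing different weights. Sections~\ref{sec.extremal} and~\ref{sec.cut} prove Theorem~\ref{thm.cut}. As in~\cite{DERST,EST}, we look at places which are likely to be joined to both $X$ and $Y$, and we use sprinkling~\cite{AKS} to cross boundaries that have been exposed. The proof in~\cite{DERST} rests on fully open balls of bounded size which percolate with probability close to 1, and in our setting nothing of the kind is given. In its place we use two extremal choices of sets. They show that a counterexample with covering probability $\theta$ produces another with covering probability larger by a fixed factor, and this cannot continue for ever. Theorems~\ref{thm.frag} and~\ref{thm.trans} are proved in Section~\ref{sec.frag}, and Theorems~\ref{thm.local} and~\ref{thm.inf} in Section~\ref{sec.local}. We close with some questions in Section~\ref{sec.concl}.

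\section{Preliminary results}\label{sec.prelim}

\subsection{Preliminary results on changing the weights}

\begin{lemma}\label{lem.jensen}
Let $A,B$ be disjoint sets and let $0<\gamma\le1$. Suppose that $w'\ge\gamma w$ on pairs meeting $A\cup B$, and $w'\ge w$ on all other pairs. If $A\ncon B$ has probability at least $x$ with the weights $w'$, then it has probability at least $x^{1/\gamma^2}$ with the weights $w$ (both at level 1).
\end{lemma}
\begin{proof}
We may assume equality in both conditions. Let $D$ be the set of vertices joined to $A$ in $G-B$. With the weights $w'$, the probability is $\Ex e^{-\gamma w(D,B)}$. Restoring the weights $w$ on the pairs meeting $B$ changes this to $\Ex e^{-w(D,B)}$, which is at least $x^{1/\gamma}$ by Jensen's inequality.

The new probability can be written as $\Ex[e^{-\gamma w(A,R)};F]$. Here $F$ is the event that there is no edge between $A$ and $B$, and $R$ is the set of vertices outside $B$ joined to $B$ in $G-A$. Restore the remaining weights and use Jensen's inequality again.
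\end{proof}

The next lemma is a form of the steepness inequality of Grimmett and Piza~\cite{GP}.

\begin{lemma}\label{lem.lip}
Let $\omega_s$ be a Poisson process of intensity $s\nu$ on a finite set. Let $f$ be an increasing function of the configuration which changes by at most $b$ when a point is added. Then for $0<\beta<\beta'$ and $x\ge0$,
\[ \pr\big(f(\omega_{\beta'})\le\Ex f(\omega_\beta)-x\big)\le(\beta/\beta')^{x/b}. \]
\end{lemma}
\begin{proof}
Let $D$ be the decreasing event $\{f\le\Ex f(\omega_\beta)-x\}$, which we may assume is non-empty. Let $N$ be the number of points, and let $H$ be the least number whose removal gives a configuration in $D$. Then $N-H$ is increasing, so by Harris's inequality
\[ s\frac{d}{ds}\pr_s(D)=\mathrm{Cov}_s(N,\ind_D)\le\mathrm{Cov}_s(H,\ind_D)=-\Ex_s[H]\,\pr_s(D). \]
For $s\ge\beta$ we have $\Ex_s[H]\ge x/b$. Now integrate.
\end{proof}

\subsection{A preliminary result on the cut around a component}

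Bounds on separation probabilities give bounds on components. The argument is taken from Hutchcroft~\cite{Hut} and~\cite[Section 2]{DERST}.

\begin{lemma}\label{lem.tail}
Let $X,Y$ be disjoint and let $\beta<\beta'$. Let $S$ be $C_X$ at level $\beta'$, and let $R$ be $C_Y$ at level $\beta$.
\begin{enumerate}
\item[(a)] $\Ex[e^{(\beta'-\beta)w(S,R)};S\cap Y=\emptyset]\le1$.
\item[(b)] If $\pr_\beta(A\ncon Y)\le e^{-\psi(A)}$ for each set $A\supseteq X$ disjoint from $Y$, then
\[ \Ex[e^{(\beta'/\beta-1)\psi(S)};S\cap Y=\emptyset]\le1. \]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Reveal $R$. If it misses $X$, reveal the set $S'$ of vertices joined to $X$ in $G-R$ at level $\beta'$. Then $S\cap Y=\emptyset$ exactly when no edge arrives between $S'$ and $R$ by level $\beta'$. This has conditional probability $e^{-(\beta'-\beta)w(S',R)}$, and when it happens $S=S'$.

(b) Given $S$ with $S\cap Y=\emptyset$, the edges of $G-S$ are unconditioned. Thus $\Ex[e^{-\beta w(S,R)}\mid S]$ is the probability that the fixed set $S$ is separated from $Y$ at level $\beta$, and is at most $e^{-\psi(S)}$. By Jensen's inequality, $\Ex[e^{(\beta'-\beta)w(S,R)}\mid S]\ge e^{(\beta'/\beta-1)\psi(S)}$. Now use (a).
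\end{proof}

\section{Extremal pairs}\label{sec.extremal}

Throughout this section we fix $0<\gamma\le1/20$, a level $\beta$ with $1+10\gamma\le\beta\le2$, and disjoint non-empty sets $X_0,Y_0$. Call $(X,Y)$ \emph{admissible} if $X\supseteq X_0$ and $Y\supseteq Y_0$ are disjoint. Given such a pair, let $U=V\setminus(X\cup Y)$. Given also $A\subseteq U$, call the vertices of $U\setminus A$ \emph{free}. Let $\Q^A_\beta$ be the law of the random graph at level $\beta$ when each weight is multiplied by the following factor.
\begin{center}
\begin{tabular}{lc}
both ends free & $1$\\
one end in $A$, the other in $U$ & $4\gamma$\\
one end free, the other in $X\cup Y$ & $3\gamma$\\
one end in $A$, the other in $X\cup Y$ & $2\gamma$\\
both ends in $X\cup Y$ & $\gamma$
\end{tabular}
\end{center}
The point of these factors is that we can expose a component at a lower level and move it into $A$, $X$ or $Y$, and there will be enough unexposed weight on its boundary to give a model of the same form at the same level.

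Let $u_\beta$ be the maximum of $\Q_\beta^\emptyset(X\ncon Y)$ over admissible pairs, and call a pair attaining it \emph{extremal}. Note that $u_\beta\ge\pr_\beta(X_0\ncon Y_0)$. For a given admissible pair, let
\[ J^X_\beta(A)=\Q^A_\beta(X\ncon Y\cup A),\qquad J^Y_\beta(A)=\Q^A_\beta(Y\ncon X\cup A), \]
and let $J_\beta(A)=J^X_\beta(A)+J^Y_\beta(A)$. All these quantities are non-increasing in $\beta$.

For $s\le\beta$, an \emph{$s$-piece} is a component of the graph on the free vertices at level $s$. Let $s\le1+\gamma$, and condition on $K$ being an $s$-piece and on its edges. The unexposed intensity between $K$ and the other free vertices is $(\beta-s)w\ge4\gamma\beta w$, and that between $K$ and $Y$ is $2\gamma\beta w+\gamma\beta w$. Hence
\begin{equation}\label{eq.reveal}
\Q^A_\beta(Y\ncon X\cup A\cup K\mid K)\le J^Y_\beta(A\cup K)\,e^{-\gamma w(K,Y)},
\end{equation}
and the same holds with $X$ and $Y$ exchanged.

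\begin{lemma}\label{lem.weakset}
For each admissible pair and each $A\subseteq U$, both $J^X_\beta(A)$ and $J^Y_\beta(A)$ are at most $u_\beta$. If $J_\beta(A)\ge(1+\delta)u_\beta$, where $\delta>0$, then $\pr_{1+5\gamma}(A\ncon X\cup Y)\ge\delta^{1/\gamma^2}$.
\end{lemma}
\begin{proof}
Let $s=(1-3\gamma)\beta$, so $s\ge1+5\gamma$. Under $\Q_\beta^A$, consider a first layer of edges, with intensity $\gamma\beta w$ between $A$ and the free vertices and intensity $sw$ between free vertices. Reveal the set $D\subseteq U$ of vertices joined to $A$ in this layer. The unexposed intensity between $D$ and $U\setminus D$ is $3\gamma\beta w$, and that between $D$ and $Y$ is at least $2\gamma\beta w$. If $Y\ncon X\cup A$ then $Y\ncon X\cup D$, and the pair $(X\cup D,Y)$ is admissible. Thus $J^Y_\beta(A)\le u_\beta\,\Ex e^{-\gamma\beta w(D,Y)}$, and similarly for $J^X_\beta(A)$. This proves the first statement.

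Since $x+y\le1+xy$ for $x,y\in[0,1]$, we also get
\[ J_\beta(A)\le u_\beta\big(1+\Ex e^{-\gamma\beta w(D,X\cup Y)}\big). \]
The last expectation is the probability that $A\ncon X\cup Y$ with weights $sw$ between free vertices and $\gamma\beta w$ elsewhere. Lemma~\ref{lem.jensen}, applied with $sw$ in place of $w$, completes the proof.
\end{proof}

The next lemma finds a set to which Lemma~\ref{lem.weakset} applies, and which is nevertheless hard to cut off.

\begin{lemma}\label{lem.bigset}
There is an absolute constant $c_0>0$ with the following property. Let $(X_0,Y_0)$ be $\theta$-covering, where $0<\theta\le1$, and let $\delta=\gamma^2\theta^2/32$. Let $(X,Y)$ be extremal, write $u_\beta=e^{-t}$, and let $L\ge1$. If
\[ t+1<c_0\gamma^7\theta^6\lambda(X_0,Y_0)/L, \]
then there is a set $K\subseteq U$ with $\lambda(K,Y_0)\ge L$ and $J_\beta(K)\ge(1+\delta)u_\beta$.
\end{lemma}
\begin{proof}
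Suppose that there is no such set. Let $\lambda=\lambda(X_0,Y_0)$ and $\sigma=\gamma\theta/2$, so that $\delta=\sigma^2/8$. We work under $\Q=\Q^\emptyset_\beta$, and write $\Q'$ and $\Ex'$ when we condition on $X\ncon Y$. We shall define a random variable whose mean is hardly affected by this conditioning, and then show that the conditioning must reduce it substantially.
\smallskip

\emph{A cut between two types of vertex.}
Let $K_z$ be the 1-piece containing $z\in U$. Then $\Ex[1-e^{-w(K_z,X\cup Y)}]=\pr_1(z\con X\cup Y)\ge\theta$. Since $1-e^{-\gamma x}\ge\gamma(1-e^{-x})$ for $x\ge0$, we can partition $V$ into $V_X\supseteq X$ and $V_Y\supseteq Y$ so that
\begin{equation}\label{eq.types}
\Ex[1-e^{-\gamma w(K_x,X)}]\ge\sigma\quad\mbox{and}\quad\Ex[1-e^{-\gamma w(K_y,Y)}]\ge\sigma
\end{equation}
for all $x\in V_X\cap U$ and $y\in V_Y\cap U$.

By \eqref{eq.reveal}, \eqref{eq.types} and Lemma~\ref{lem.weakset}, we have $\Q(X\ncon Y,\,y\ncon Y)\le(1-\sigma)u_\beta$ for each $y\in V_Y$. As the pair is extremal, this says that $\Q'(y\con Y)\ge\sigma$. Let $R$ be the set of vertices joined to $Y$ in $G-X$; then $\Ex'w(X,R)\ge\sigma w(X,V_Y)$. On the other hand $\Q(X\ncon Y\mid R)\le e^{-\gamma w(X,R)}$, so $\Ex'e^{\gamma w(X,R)}\le e^t$. By Jensen's inequality, $w(X,V_Y)\le t/(\gamma\sigma)$. The same bound holds for $w(Y,V_X)$.

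Decompose a maximum flow from $X_0$ to $Y_0$, with capacities $w$, into weighted paths. On each path choose one pair leading from $V_X$ to $V_Y$. For a pair $e$ inside $U$, let $\mu(e)\le w(e)$ be the total weight of the paths which chose $e$. Then the total mass of $\mu$ satisfies
\[ \lambda-2t/(\gamma\sigma)\le|\mu|\le\lambda. \]
For $K\subseteq U$ let $m(K)$ be the $\mu$-mass of the pairs meeting $K$. The corresponding paths give a flow from $K$ to $Y_0$, so $\lambda(K,Y_0)\ge m(K)$.
\smallskip

\emph{The random variable.}
Independently \emph{mark} each edge on a pair $e$ inside $U$ with probability $\mu(e)/w(e)$. For an $s$-piece $K$, let $N(K)$ be its number of marked edges (at level $s$). Let $\ell=\lceil32L/\sigma^2\rceil$, and put
\[ \varphi(K)=\max\{N(K)-\ell,0\},\qquad f_s=\sum_K\varphi(K), \]
where sums over $K$ are always over the $s$-pieces. The function $f_s$ is increasing, and changes by at most $\ell+1$ when an edge is added. Also $0\le\Ex f_s\le2\lambda$.

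Divide $[1,1+\gamma]$ into $r=\lceil16/\sigma^2\rceil$ equal intervals. For one of them, say $[s',s]$, we have $\Ex f_s-\Ex f_{s'}\le\sigma^2\lambda/8$. Fix this $s$. Since $\log(s/s')\ge\gamma/(2r)$, Lemma~\ref{lem.lip} gives
\[ \Q'(f_s\le\Ex f_{s'}-x)\le\exp\Big(t-\frac{\gamma x}{2r(\ell+1)}\Big). \]
Integrating the minimum of this bound and 1 over $x\ge0$, we obtain
\begin{equation}\label{eq.lower}
\Ex'f_s\ge\Ex f_s-\sigma^2\lambda/8-2r(\ell+1)(t+1)/\gamma.
\end{equation}

\emph{The effect of conditioning.}
Let $\kappa(K)=(1-e^{-\gamma w(K,X)})(1-e^{-\gamma w(K,Y)})$. If $X\ncon Y$ and $K$ is an $s$-piece, then $Y\ncon X\cup K$ or $X\ncon Y\cup K$. So \eqref{eq.reveal} gives
\[ \Q(X\ncon Y\mid K)\le J_\beta(K)(1-\kappa(K)). \]
We always have $J_\beta(K)\le2u_\beta$, and by our supposition $J_\beta(K)\le(1+\delta)u_\beta$ when $m(K)\ge L$. Therefore
\begin{equation}\label{eq.upper}
\Ex'f_s\le\Ex f_s+2\delta\lambda+\Ex\sum_K\varphi(K)\ind_{m(K)<L}-\Ex\sum_K\varphi(K)\kappa(K).
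\end{equation}

To estimate the two sums we use the Mecke formula: the mean of a sum over the marked edges is found by inserting one extra marked edge on $e$, and summing over $e$ with weight $s\mu(e)$. For the first sum, explore the piece containing the inserted edge one vertex at a time, stopping just before the set of processed vertices would reach $m\ge L$. The expected number of other marked edges found is at most $sL$. If the piece has $m<L$ and $N>\ell$, then at least $\ell$ are found. By Markov's inequality,
\[ \Ex\sum_K\varphi(K)\ind_{m(K)<L}\le s|\mu|\cdot sL/\ell\le\sigma^2\lambda/8. \]

For the second sum, the Mecke formula, Harris's inequality and \eqref{eq.types} show that $\Ex\sum_KN(K)\kappa(K)\ge\sigma^2|\mu|$. Next, $\Ex\sum_K\kappa(K)$ is the expected number of $s$-pieces with an edge to $X$ and an edge to $Y$, when the pairs between $U$ and $X\cup Y$ have intensity $\gamma w$. It is therefore at most the expected maximum number of edge-disjoint paths from $X$ to $Y$ under $\Q^\emptyset_{\beta/(1+\gamma)}$. Applying Lemma~\ref{lem.lip} to this maximum gives $\Ex\sum_K\kappa(K)\le t/\log(1+\gamma)\le2t/\gamma$. Thus
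\[ \Ex\sum_K\varphi(K)\kappa(K)\ge\sigma^2\lambda-2\sigma t/\gamma-2\ell t/\gamma. \]

Substituting in \eqref{eq.upper} and comparing with \eqref{eq.lower}, we find that
\[ \tfrac12\sigma^2\lambda\le\frac2\gamma\big(\sigma+\ell+r(\ell+1)\big)(t+1)=O\big(L(t+1)\gamma^{-1}\sigma^{-4}\big), \]
with an absolute implied constant. This is a contradiction if $c_0$ is small enough.
\end{proof}

The last two lemmas turn a weak bound on separation probabilities into an exponential one.

\begin{lemma}\label{lem.boost}
Let $(X_0,Y_0)$ be $\theta$-covering, where $0<\theta\le1$, let $\delta=\gamma^2\theta^2/32$ and let $L\ge1$. Suppose that $\pr_{1+5\gamma}(K\ncon X_0\cup Y_0)<\delta^{1/\gamma^2}$ for each set $K$ disjoint from $X_0\cup Y_0$ with $\lambda(K,Y_0)\ge L$. Then
\[ \pr_{1+10\gamma}(X_0\ncon Y_0)\le\exp\big(1-c_0\gamma^7\theta^6\lambda(X_0,Y_0)/L\big). \]
\end{lemma}
\begin{proof}
Take $\beta=1+10\gamma$. By Lemma~\ref{lem.weakset}, the conclusion of Lemma~\ref{lem.bigset} fails. So $u_\beta$ is at most the right side above.
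\end{proof}

\section{Proof of Theorem~\ref{thm.cut}}\label{sec.cut}

It remains to prove the weak bound. The main step is to increase the covering probability of a counterexample. Fix $0<\theta_0\le1$ and $0<\gamma\le1/20$, and let
\[ \delta=\gamma^2\theta_0^2/32,\qquad\zeta=(\delta/2)^{1/\gamma^2},\qquad\eta=\delta\gamma\theta_0\zeta/200. \]
It is essential that the gain $\zeta$ in the next lemma does not depend on $t$ or $\rho$.

\begin{lemma}\label{lem.increment}
For all $t\ge0$ and $0<\rho\le1/4$ there is $t'$, and for each $L\ge1$ there is then $\Lambda$, such that the following holds in every network. Let $\theta\ge\theta_0$ and $1+10\gamma+\rho\le\beta\le2$. Suppose that $(X_0,Y_0)$ is $\theta$-covering, with
\[ \pr_\beta(X_0\ncon Y_0)\ge e^{-t}\quad\mbox{and}\quad\lambda(X_0,Y_0)\ge\Lambda. \]
Then there is a $(1+\zeta/2)\theta$-covering pair $(A,T)$ with
\[ \pr_{\beta-2\rho}(A\ncon T)\ge e^{-t'}\quad\mbox{and}\quad\lambda(A,T)\ge L. \]
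\end{lemma}
\begin{proof}
\emph{Choice of $A$ and $T$.}
We have $e^{-t}\le u_b\le1$ for $b\le\beta$. Divide $[\beta-\rho,\beta]$ into $\lceil(t+1)/\log(1+\delta/4)\rceil$ equal intervals. One of them, say $[b_1,b_2]$, has $u_{b_1}\le(1+\delta/4)u_{b_2}$. Let $u=u_{b_1}$, and fix a pair $(X,Y)$ which is extremal at level $b_2$. If $\Lambda$ is large enough, Lemma~\ref{lem.bigset} gives a set $K\subseteq U$ with $\lambda(K,Y_0)\ge L$ and
\[ J_{b_2}(K)\ge(1+\delta)u_{b_2}\ge(1+\delta/2)u. \]
By Lemma~\ref{lem.weakset}, the functions $J^X_b$ and $J^Y_b$ are bounded by $u$ for all $b\in[b_1,b_2]$.

Let $M(b)$ be the maximum of $J_b(A)$ over $K\subseteq A\subseteq U$. On $[b_1,b_2]$ it is non-increasing, and lies between $(1+\delta/2)u$ and $2u$. Divide $[b_1,b_2]$ into $\lceil1/\eta\rceil$ equal intervals, and choose one, say $[b,b']$, with $M(b)-M(b')\le\eta u$. Note that $\alpha=b'/b-1\le1$ has a positive lower bound depending only on $\theta_0,\gamma,t,\rho$. Let $A$ attain $M(b')$. Then
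\begin{equation}\label{eq.nearmax}
J_b(A)\ge M(b)-\eta u\quad\mbox{and}\quad J_b(A)-J_{b'}(A)\le\eta u.
\end{equation}
Also, Lemma~\ref{lem.weakset} at level $b'$ gives
\begin{equation}\label{eq.Aweak}
\pr_1(A\ncon X\cup Y)\ge\zeta.
\end{equation}

From now on `free' refers to this set $A$. Write $\Q=\Q_b^A$, and let $E_X$ and $E_Y$ be the events $\{X\ncon Y\cup A\}$ and $\{Y\ncon X\cup A\}$. Let $T_Y$ consist of $Y$ and the free vertices $z$ with
\begin{equation}\label{eq.TY}
\Q(E_Y,\,z\con Y)\ge8\eta u.
\end{equation}
Since $\Q(E_Y)\ge\delta u/2$, inequality \eqref{eq.TY} holds for $z\in Y$ too. Define $T_X$ symmetrically, and let $T=T_X\cup T_Y$. Clearly $\lambda(A,T)\ge\lambda(K,Y_0)\ge L$.
\smallskip

\emph{The covering probability increases.}
Let $z\notin A\cup T$, and let $K_z$ be the 1-piece containing $z$. Let $\pi=\Ex[1-e^{-w(K_z,X\cup Y)}]$, which is the probability that $z$ is joined to $X\cup Y$ in $G-A$ at level 1. By \eqref{eq.reveal},
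\[ \Q(E_X,\,z\ncon X)+\Q(E_Y,\,z\ncon Y)\le\Ex F, \]
where
\[ F=J_b^X(A\cup K_z)e^{-\gamma w(K_z,X)}+J_b^Y(A\cup K_z)e^{-\gamma w(K_z,Y)}. \]
Either $J_b(A\cup K_z)\le M(b)-\delta u/4$, or $J_b(A\cup K_z)\ge(1+\delta/4)u$. In the second case both $J_b^X(A\cup K_z)$ and $J_b^Y(A\cup K_z)$ are at least $\delta u/4$, and their sum is at most $M(b)$. So in either case
\[ F\le M(b)-\tfrac14\delta u\big(1-e^{-\gamma w(K_z,X\cup Y)}\big), \]
and hence $\Ex F\le M(b)-\delta\gamma\pi u/4$. Using \eqref{eq.nearmax} and $z\notin T$, we get
\[ 16\eta u\ge\Q(E_X,\,z\con X)+\Q(E_Y,\,z\con Y)\ge J_b(A)-\Ex F\ge\delta\gamma\pi u/4-\eta u. \]
Thus $\pi\le\theta\zeta/2$.

A path from $z$ to $X\cup Y$ which meets $A$ contains edge-disjoint paths from $z$ to $A$ and from $A$ to $X\cup Y$. By the BK inequality and \eqref{eq.Aweak},
\[ \theta\le\pr_1(z\con X\cup Y)\le\theta\zeta/2+(1-\zeta)\,\pr_1(z\con A). \]
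It follows that $\pr_1(z\con A)\ge(1+\zeta/2)\theta$, as required.
\smallskip

\emph{The sets $A$ and $T$ can be separated.}
Choose an integer $k$, depending only on $\theta_0,\gamma,t,\rho$, such that $(1-\alpha^2)^{4\eta k}\le1/4$. We claim that, with $\Q$-probability at least $1/2$, there are fewer than $k$ edge-disjoint paths from $X\cup A$ to $T_Y$.

Suppose not, and let $\omega$ and $\omega'$ be independent samples from $\Q$. Let $S=C_{X\cup A}$ and $R=C_Y$ in $\omega$. Given $k$ such paths in $\omega'$, let $N$ be the number of them which end in $R$. By \eqref{eq.TY}, $\Ex[N;\omega\in E_Y\mid\omega']\ge8\eta uk$. Since $N\le k$ and $\Q(E_Y)\le u$, the conditional probability that $\omega\in E_Y$ and $N\ge4\eta k$ is at least $4\eta u$. So, with probability at least $2\eta u$, we have $\omega\in E_Y$ and $\omega'$ contains at least $4\eta k$ edge-disjoint paths from $S$ to $R$. We may shorten these paths so that only their first and last edges meet $S\cup R$.

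Let $\tilde\omega$ agree with $\omega$ on the pairs meeting $S\cup R$, and with $\omega'$ elsewhere. Revealing $S\cup R$ exposes only the pairs which meet it, so $\tilde\omega$ has law $\Q$. Also $\tilde\omega\in E_Y$ exactly when $\omega\in E_Y$. Now add to $\tilde\omega$ each edge of $\omega'$ meeting $S\cup R$, independently with probability $\alpha$. Given $\tilde\omega$, the added edges form a Poisson process with at most $\alpha$ times the intensity of $\Q$. Thus by adding further edges we can obtain a sample from $\Q^A_{b'}$. Each of our paths is completed with probability at least $\alpha^2$, independently, and a completed path destroys $E_Y$. Therefore
\[ J_b^Y(A)-J_{b'}^Y(A)\ge\tfrac34\cdot2\eta u>\eta u. \]
This contradicts \eqref{eq.nearmax}, and proves the claim.

When there are fewer than $k$ such paths, fewer than $k$ edges separate $A$ from $T_Y$. We pass from level $b$ to level $\beta-2\rho$ by deleting each edge independently with probability at least $\rho/2$. Hence $\Q^A_{\beta-2\rho}(A\ncon T_Y)\ge\frac12(\rho/2)^k$. The same holds for $T_X$, and so by Harris's inequality $\Q^A_{\beta-2\rho}(A\ncon T)\ge\frac14(\rho/2)^{2k}$. All the pairs with reduced weight meet $A\cup T$, so Lemma~\ref{lem.jensen} gives
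\[ \pr_{\beta-2\rho}(A\ncon T)\ge\big(\tfrac14(\rho/2)^{2k}\big)^{1/\gamma^2}. \]
This bound does not depend on $L$, and we define $t'$ accordingly.
\end{proof}

\begin{lemma}\label{lem.weak}
For all $\theta_0,\eps\in(0,1]$ and $t\ge0$ there is $\Lambda$ such that, in every network, each $\theta_0$-covering pair with $\lambda(X,Y)\ge\Lambda$ has $\pr_{1+\eps}(X\ncon Y)<e^{-t}$.
\end{lemma}
\begin{proof}
Let $\gamma=\eps/20$, choose $r$ with $(1+\zeta/2)^r\theta_0>1$, and let $\rho=\eps/(4r)$. Put $t_0=t$, and let $t_{i+1}$ be the value $t'$ which Lemma~\ref{lem.increment} gives for $t_i$. Put $\Lambda_r=t_r+1$. Working downwards, let $\Lambda_i\ge1$ be the value $\Lambda$ which the lemma gives for $t_i$ and $L=\Lambda_{i+1}$.

Suppose that the result fails for $\Lambda=\Lambda_0$. After $r$ applications of Lemma~\ref{lem.increment} we have a pair $(A,T)$ with $\pr_{1+\eps/2}(A\ncon T)\ge e^{-t_r}$ and $\lambda(A,T)\ge t_r+1$, which is $\theta$-covering for some $\theta>1$. The last condition forces $A\cup T=V$. But then $\pr_{1+\eps/2}(A\ncon T)\le e^{-w(A,T)}\le e^{-t_r-1}$, a contradiction.
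\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.cut}]
Let $\gamma=\eps/20$. If $K$ is non-empty and disjoint from $X\cup Y$, then $(K,X\cup Y)$ is $\theta$-covering and $\lambda(K,X\cup Y)\ge\lambda(K,Y)$. So Lemma~\ref{lem.weak}, with $5\gamma$ in place of $\eps$, shows that the hypothesis of Lemma~\ref{lem.boost} holds for some $L=L(\theta,\eps)$. Thus $\pr_{1+\eps}(X\ncon Y)\le e^{1-c\lambda(X,Y)}$ for some $c=c(\theta,\eps)>0$.

To remove the factor $e$, apply this bound to $j$ disjoint copies of the network, taking the unions of the copies of $X$ and of $Y$. This gives $\pr_{1+\eps}(X\ncon Y)^j\le e^{1-cj\lambda(X,Y)}$, and we let $j\to\infty$.
\end{proof}

\section{The fragment: proofs of Theorems~\ref{thm.frag} and~\ref{thm.trans}}\label{sec.frag}

We first show that two different components are unlikely to have a large minimum cut between them.

\begin{lemma}\label{lem.two}
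For all $\theta,\eps\in(0,1]$ there is $c>0$ with the following property. Let $(X,Y)$ be $\theta$-covering, let $S$ be $C_X$ at level $1+\eps$, and let $R$ be $C_Y$ at level $1+\eps/2$. Then for each $x\ge0$,
\[ \pr\big(S\cap Y=\emptyset\mbox{ and }\lambda(S,R)\ge x\big)\le2e^{-cx}. \]
\end{lemma}
\begin{proof}
Condition on $S$, with $S\cap Y=\emptyset$. For each $A\supseteq Y$ disjoint from $S$, the pair $(A,S)$ is $\theta$-covering. Apply Theorem~\ref{thm.cut} to these pairs at level $1+\eps/4$, and then Lemma~\ref{lem.tail}(b) to the pair $(Y,S)$ with upper level $1+\eps/2$. Averaging over the edges which meet the fixed set $S$, we can write the result as
\[ \Ex\big[e^{c_1\lambda(S,R)-(1+\eps/2)w(S,R)}\mid S\big]\le1, \]
where $c_1=c_1(\theta,\eps)>0$. So the part of our event on which $w(S,R)\le c_1x/4$ has probability at most $e^{-c_1x/2}$. By Lemma~\ref{lem.tail}(a), the rest has probability at most $e^{-\eps c_1x/8}$.
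\end{proof}

\subsection{Proof of Theorem~\ref{thm.frag}}

Every pair of disjoint non-empty sets is now $\theta$-covering. Let $c$ be as in Lemma~\ref{lem.two}, and let $j=\lfloor c\,\Phi(k)/(2\log(8/\theta))\rfloor$. We may assume that $j\ge4/\theta$, since otherwise $\Phi(k)$ is bounded. Let $m=n/j\le\theta n/4$.

Call a vertex \emph{heavy} if its component at level $1+\eps/2$ has more than $m$ vertices. Let $f$ be the sum of $\max\{|K|-m,0\}$ over the components $K$. This is increasing, changes by at most $m$ when an edge is added, and has mean at least $\Ex|C_v|-m\ge3\theta n/4$ at level 1. By Lemma~\ref{lem.lip}, there are at least $\theta n/2$ heavy vertices, except with probability at most $(1+\eps/2)^{-\theta j/4}$.

Let $B$ be the event that there are at least $\theta n/2$ heavy vertices, and that at level $1+\eps$ we have $v\in\cZ$ and $|C_v|\ge k$. Independently choose vertices $x,y_1,\dots,y_j$, where the $y_i$ are uniform, and $x$ is $v$ with probability $1/2$ and uniform otherwise. Let $S$ be the component of $x$ at level $1+\eps$.

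Condition on a configuration in $B$. With probability at least $\theta/8$, the set $S$ has at least $k$ vertices and misses at least $\theta n/4$ heavy vertices. Indeed, either $x=v$ will do; or $C_v$ contains at least $\theta n/4$ heavy vertices, and then any $x$ in the largest component will do.

Now reveal the $y_i$ in turn. We ask that each be heavy and outside $S$. As long as the components at level $1+\eps/2$ of the earlier $y_i$ cover fewer than $\theta n/8$ vertices, we also ask that the next one lie outside these components. Each request is met with conditional probability at least $\theta/8$. If all are met, then since $jm=n$ the union $R$ of the components of the $y_i$ has at least $\theta n/8\ge k$ vertices, and so $\lambda(S,R)\ge\Phi(k)$.

Averaging Lemma~\ref{lem.two} over $X=\{x\}$ and $Y=\{y_1,\dots,y_j\}$ now gives $(\theta/8)^{j+1}\pr(B)\le2e^{-c\Phi(k)}$. Hence $\pr(B)\le(16/\theta)e^{-c\Phi(k)/2}$, which yields the first statement. The second follows from Markov's inequality. \qed

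\subsection{Proof of Theorem~\ref{thm.trans}}

We use two published results about a connected vertex-transitive simple graph. Write $B_r(x)$ for the ball of radius $r$ around $x$, and $|B_r|$ for its size.
\begin{enumerate}
\item[(A)] \cite[Theorem 2.1]{EH} If $n\ge2\eps^{-3}$, and $L_1\ge\eps n$ in $G_{p_0}$ with probability at least $\eps$, then any two vertices are joined in $G_{p_0}$ with probability at least $\theta=\exp(-10^5\eps^{-18})$.
\item[(B)] \cite[Section 1]{TT} There are absolute constants $c,C>0$ such that, if $|B_r|\le cr^2$ for some $r\ge1$, then $|B_{r'}|\le C(r'/r)|B_r|$ for all $r'\ge r$.
\end{enumerate}
Give each edge weight $w=\log(1/q)/(1+\eps)$. Then $G_p$ is level $1+\eps$, and by convexity level 1 dominates $G_{(1-\eps)p}$. Part (a) follows at once from (A) and Theorem~\ref{thm.frag}.

\begin{proof}[Proof of Theorem~\ref{thm.trans} part (b)]
We assume that $n$ is large; implied constants may depend on $d$ and $\eps$. Let $D$ be the diameter of $G$, and let $b=n/D$. From (B) with $r'=D$, and by packing balls along a geodesic of length $D$, we have
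\begin{equation}\label{eq.growth}
c'r\min\{r,b\}\le|B_r|\le3rb\qquad(1\le r\le D)
\end{equation}
for an absolute constant $c'>0$.

Let $\partial^+W$ be the set of vertices outside $W$ with a neighbour in $W$. We recall the averaging argument of Coulhon and Saloff-Coste~\cite{CS}. From each vertex $x$, follow a uniformly random geodesic to a uniformly random vertex of $B_r(x)$. By transitivity, each vertex is entered by at most $r$ of these paths on average. Hence
\begin{equation}\label{eq.average}
\sum_{x\in W}|B_r(x)\setminus W|\le r\,|B_r|\,|\partial^+W|.
\end{equation}
Taking the least $r$ with $|B_r|\ge2|W|$ and using \eqref{eq.growth}, we obtain an absolute constant $0<c_*\le1$ such that
\begin{equation}\label{eq.iso}
|\partial^+W|\ge c_*\min\{|W|^{1/2},b\}\qquad\mbox{whenever }|W|\le n/2.
\end{equation}

By (A) we have $dw\ge\theta$. So if $b$ exceeds a sufficiently large multiple of $\log n$, the result follows from \eqref{eq.iso}, part (a) and a union bound. We may thus assume that $b=O(\log n)$.

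Let $\Gamma=(v_0,\dots,v_D)$ be a geodesic. At least $D/2$ of the spheres around $v_0$ of radius less than $D$ have at most $2b$ vertices. In $G_{(1-\eps)p}$, each of them has no edge to the next sphere with probability at least $\eps^{2bd}$, independently. So $\theta\le\exp(-\eps^{2bd}D/2)$, and it follows that $b=\Theta(\log n)$. In this remaining case we show that $G$ looks like a thin tube, and that a single component runs along it.
\smallskip

\emph{The tube.}
For each vertex $y$ let $v_{\pi(y)}$ be a nearest vertex of $\Gamma$. We claim that, for some integer $h=O(\log n)$, each $y$ with $h\le\pi(y)\le D-h$ is at distance less than $h$ from $\Gamma$. The argument is from~\cite{BFT}. Suppose that $y$ is a counterexample, and let $2r+1\le h$. Take $v_{\pi(y)}$, the two vertices of $\Gamma$ at distance $2r+1$ from it, and the vertex at distance $2r+1$ from it on a geodesic to $y$. The $r$-balls around these four vertices are disjoint, so $|B_{3r+1}|\ge4|B_r|$. If $h/b$ is a large enough constant, iterating this from $r=\lceil b\rceil$ contradicts \eqref{eq.growth}.

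It follows that $\pi$ changes by at most $2h$ along any edge at such a vertex $y$. For an interval $I=[a,a']$, let $G_I$ be the graph induced on $\pi^{-1}(I)$, with \emph{ends} $\pi^{-1}([a,a+2h])$ and $\pi^{-1}([a'-2h,a'])$. Consider $I=[0.1D,0.3D]$ and $I=[0.4D,0.6D]$. In each case the ends form a $\theta$-covering pair in $G_I$, since a path to $v_0$ must meet an end before it leaves $G_I$. Minimum cuts between the ends in these two graphs together separate $\pi^{-1}((0.3D,0.4D))$ from $\pi^{-1}([0,0.1D))$ in $G$. Both these sets have at least $D/11$ vertices, so by \eqref{eq.iso} one of the cuts has at least $c_*b/2$ edges. Fix the corresponding $I$.

By Theorem~\ref{thm.cut}, whp there is a path in $G_I$ between its ends at level $1+\eps/2$. Such a path comes within distance $4h$ of every vertex of $G_I$. Also $G_I$ contains a ball of $G$ of radius $D/25$, centred on $\Gamma$. By \eqref{eq.growth}, we may cover $G$ with $O(1)$ balls $B_{D/100}(x_i)$. By transitivity, whp for each $i$ there is a component $R_i$ at level $1+\eps/2$ which comes within distance $4h$ of every vertex of $B_{D/25}(x_i)$.

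By Lemma~\ref{lem.two} and a union bound over pairs of vertices, there is $\ell=O(\log n)$ such that whp the following also holds: if a component $S$ of $G_p$ does not contain $R_i$, then at most $\ell$ edges of $G$ separate $S$ from $R_i$. Assume both these events.
\smallskip

\emph{Large components contain the $R_i$.}
We claim that, for a suitable constant $M$, each component $S$ of $G_p$ which meets $B_{D/50}(x_i)$ and has at least $M\log^2n$ vertices contains $R_i$. This will finish the proof. Indeed, if the balls of the cover around $x_i$ and $x_j$ meet or are adjacent, then the claim applies to the component containing $R_j$. So all the $R_i$ lie in one component, and no other component has $M\log^2n$ vertices.

Suppose that the claim fails for $S$. Take $W\supseteq S$, disjoint from $R_i$, with at most $\ell$ boundary edges. Let $\xi=(c_*/9)^2$, and choose an integer $r=\Theta(\log n)$ with $r\ge16h$ and $\xi r/100>\ell$. Since $S$ is connected, it has at least $M\log^2n$ vertices in $B_{D/25}(x_i)$. By \eqref{eq.growth} and \eqref{eq.average}, if $M$ is large enough then one of them, say $y$, satisfies
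\[ |B_r(y)\setminus W|\le\frac{3r^2b\ell}{M\log^2n}\le\min\{b^2,\xi r^2/100\}. \]
Let $z_j$ be the number of vertices outside $W$ at distance $j$ from $y$. Because of $R_i$, we have $z_j\ge1$ for $r/4\le j\le r$.

For each integer $s\in[r/2,3r/4]$, let $a=a(s)$ be the least of $1,2,4,\dots$ such that
\[ \sum_{|j-s|\le2a}z_j<4\xi a^2. \]
Then $2\le a\le r/8$, and by minimality $\sum_{|j-s|\le a}z_j\ge\xi a^2$. Choose radii $j\in[s-2a,s-a)$ and $j'\in(s+a,s+2a]$ with $z_j,z_{j'}\le4\xi a$. Let $F$ be the set of vertices outside $W$ whose distance from $y$ is strictly between $j$ and $j'$. Then $\xi a^2\le|F|\le b^2$, so \eqref{eq.iso} gives $|\partial^+F|\ge9\xi a$. At most $8\xi a$ of these vertices lie outside $W$. Hence at least $\xi a$ boundary edges of $W$ have their end in $W$ at a distance from $y$ in the interval $[s-2a,s+2a]$.

These intervals cover the integers in $[r/2,3r/4]$. Choosing them greedily, longest first, we find a disjoint subfamily with $\sum a(s)\ge r/100$. So $W$ has at least $\xi r/100>\ell$ boundary edges, a contradiction.
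\end{proof}

\section{Locality: proofs of Theorems~\ref{thm.local} and~\ref{thm.inf}}\label{sec.local}

\subsection{Proof of Theorem~\ref{thm.local}}

We repeatedly double the size of the components that we can guarantee. The total increase in level stays small because the bound in Lemma~\ref{lem.boost} is polynomial in $\gamma$. All estimates below hold once $k$ is large in terms of $\theta$ and $\eps$. For $i\ge0$ let
\[ k_i=2^ik,\qquad\gamma_i=(\log_2k_i)^{-2},\qquad h_i=\gamma_i^{-3}/k_i. \]
Let $\beta_0=1+\eps/4$ and $\beta_{i+1}=(1+\gamma_i)(1+10\gamma_i)\beta_i$. Since $\sum_i\gamma_i\le2/\log_2k$, each $\beta_i$ is at most $1+\eps/2$.

Form $G_i$ from $G$ by adding a `ghost' vertex $g$ (as in~\cite{AB}), joined to every vertex with weight $h_i$. The sets $C_A$ always refer to $G$, so that in $G_i$ we have
\begin{equation}\label{eq.ghost}
\pr_\beta(A\ncon g\mid C_A)=e^{-\beta h_i|C_A|}.
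\end{equation}
The minimum cut between $A$ and $g$ in $G_i$ is
\[ \lambda_i(A)=\min\{w(\partial S)+h_i|S|:A\subseteq S\subseteq V\}, \]
which is non-decreasing in $A$ and non-increasing in $i$. Let $N$ be the least index with $n<2k_N\gamma_N^{-40}$. For $i<N$, each set $A$ with $|A|\ge k_i$ has $\lambda_i(A)\ge\gamma_i^{-40}$: use (i) if $|S|\le n/2$, and the term $h_i|S|$ otherwise.

We prove by induction on $i<N$ that, for each non-empty $A\subseteq V$ and each $x\ge\gamma_i^{-40}$,
\begin{equation}\label{eq.step}
\pr_{\beta_{i+1}}\big(|C_A|<k_{i+1}\mbox{ and }\lambda_i(C_A)\ge x\big)\le e^{-\sqrt x}.
\end{equation}

Let $i\le N$, and suppose that \eqref{eq.step} holds for all smaller indices. If $|C_A|\ge k$ at level $\beta_0$ but $|C_A|<k_i$ at level $\beta_i$, then for some $j<i$ we have $k_j\le|C_A|<k_{j+1}$ at level $\beta_{j+1}$. In that case $\lambda_j(C_A)\ge\max\{\gamma_j^{-40},\lambda_i(A)\}$. Since $\sum_j\exp(-\gamma_j^{-20}/2)\le\theta/10$, we obtain
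\begin{equation}\label{eq.telescope}
\pr_{\beta_i}(|C_A|<k_i)\le\pr_{\beta_0}(|C_A|<k)+\tfrac{\theta}{10}\exp\big(-\tfrac12\lambda_i(A)^{1/2}\big).
\end{equation}
In particular, by (ii),
\begin{equation}\label{eq.vertex}
\pr_{\beta_i}(|C_v|\ge k_i)\ge0.9\,\theta\quad\mbox{for each }v.
\end{equation}
So in $G_i$ at level $\beta_i$, each vertex is joined to $g$ with probability at least $\theta/2$.

The same is true in $G_0$ at level 1. Hence Theorem~\ref{thm.cut} and \eqref{eq.ghost} give
\[ \pr_{\beta_0}(|C_A|<k)\le\exp\big(2\gamma_0^{-3}-c\lambda_0(A)\big), \]
where $c=c(\theta/2,\eps/4)$. Combining this with \eqref{eq.ghost} and \eqref{eq.telescope}, we see that each set $A$ with $\lambda_i(A)\ge4\gamma_i^{-6}$ satisfies, in $G_i$,
\[ \pr_{\beta_i}(A\ncon g)\le3\exp(-\gamma_i^{-3})<(\gamma_i^2\theta^2/128)^{1/\gamma_i^2}. \]
We may therefore apply Lemma~\ref{lem.boost} to $G_i$ with its weights multiplied by $\beta_i$, taking $Y_0=\{g\}$, $\gamma=\gamma_i$, $L=4\gamma_i^{-6}$ and covering probability $\theta/2$. For every non-empty $A\subseteq V$ this gives
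\[ \pr_{(1+10\gamma_i)\beta_i}(A\ncon g)\le\exp\big(1-\gamma_i^{14}\lambda_i(A)\big). \]
By Lemma~\ref{lem.tail}(b) and Markov's inequality,
\[ \pr_{\beta_{i+1}}\big(A\ncon g\mbox{ and }\lambda_i(C_A)\ge x\big)\le\exp(1-\gamma_i^{15}x). \]
So by \eqref{eq.ghost} the left side of \eqref{eq.step} is at most $\exp(1+4\gamma_i^{-3}-\gamma_i^{15}x)$. This is at most $e^{-\sqrt x}$ for $x\ge\gamma_i^{-40}$, and the induction is complete. In particular \eqref{eq.vertex} holds for $i=N$.
\smallskip

It remains to merge the components that we have found. Let $a=\log_2k_N$, so that $n/k_N<2a^{80}$. Call a component at level $\beta_N$ \emph{large} if it has at least $k_N$ vertices. A random sample of $\lceil a^{90}\rceil$ vertices misses some large component with probability at most $2a^{80}\exp(-a^{10}/2)\le\theta^2/10$. So we may fix a set $Z$ of at most $\lceil a^{90}\rceil$ vertices which meets every large component with probability at least $1-\theta^2/10$.

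By \eqref{eq.vertex}, each partition of $Z$ into two non-empty parts is $\theta/2$-covering for the weights $\beta_Nw$. By (i), the minimum cut between two disjoint sets of size at least $k_N$ is at least $a^{100}$. Suppose that two large components which meet $Z$ are still separated at level $(1+\eps/4)\beta_N\le1+\eps$. Let $X$ be the part of $Z$ which is joined to the first of them at this level, and let $Y=Z\setminus X$. Then the event in Lemma~\ref{lem.two} occurs for $(X,Y)$, with weights $\beta_Nw$, with $\eps/4$ in place of $\eps$, and with $x=a^{100}$. By a union bound over partitions, this has probability at most $2^{|Z|+1}\exp(-c'a^{100})\le\theta^2/10$, where $c'=c'(\theta,\eps)>0$.

Finally, by \eqref{eq.vertex} and Harris's inequality, any two given vertices both lie in large components with probability at least $0.81\,\theta^2$. So they are joined at level $1+\eps$ with probability at least $0.61\,\theta^2$. \qed

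\subsection{Proof of Theorem~\ref{thm.inf}}

Let $W$ be a finite set containing $v$. Contract $V\setminus W$ to a single vertex $y$, adding the weights of parallel pairs.

For part (a), each pair $(A,\{y\})$ with $\emptyset\ne A\subseteq W$ is $\theta$-covering, and its minimum cut is at least $\Phi(|A|)$. Theorem~\ref{thm.cut} at level $1+\eps/2$ and Lemma~\ref{lem.tail}(b) give
\[ \pr_{1+\eps}(C_v\subseteq W\mbox{ and }|C_v|\ge k)\le e^{-c\,\Phi(k)}. \]
Now let $W$ increase to $V$.

For part (b), make $y$ a vertex of a new complete graph on more than $|W|+k$ vertices. Let $n$ be the size of the resulting network. Give the new pairs a weight which is at least $(\log_2n)^{100}$, and so large that the complete graph is connected at level 1 with probability at least $1/2$. A set of at most $n/2$ vertices either lies in $W$ or splits the complete graph. So Theorem~\ref{thm.local} applies with $\theta/2$ in place of $\theta$, and gives $\pr_{1+\eps}(v\con V\setminus W)\ge\theta^2/8$. Again let $W$ increase to $V$. \qed

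\section{Concluding remarks}\label{sec.concl}

The constant in Theorem~\ref{thm.cut} comes from iterating Lemma~\ref{lem.increment}, and is extremely small. The path example in Section~\ref{sec.intro} shows that it can be at most $\eps$. Can it be taken polynomial in $\theta$ and $\eps$? This would allow both parameters to tend to 0, and so give information about the barely supercritical phase in general graphs.

We also do not know the weakest isoperimetric condition under which Theorem~\ref{thm.local} holds. In view of~\cite{HST}, a natural candidate is that the sum of $1/\Phi(2^ik)$ over $i\ge0$ be small in terms of $\theta$ and $\eps$.

\end{document}
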